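\documentclass[a4paper,12pt]{amsart}
\usepackage[text={160mm,232mm},centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheoremstyle{named}{}{}{\itshape}{}{\bfseries}{.}{.5em}{#3}
\theoremstyle{named}
\newtheorem*{namedtheorem}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathbb D}
\newcommand{\EE}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\PGL}{\mathrm{PGL}_2^+(\mathbb Q)}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
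\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\av}{\mathrm{av}}
\newcommand{\Sch}{\mathrm{Sch}}
\newcommand{\lle}{\preccurlyeq}
\newcommand{\smt}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title{Endomorphisms of small norm of modular jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Up to sign, the automorphisms of a curve are the endomorphisms $\phi$ of its jacobian with $\phi^\dagger\phi=1$. We show that on every congruence modular curve of large genus $g$, each endomorphism of the jacobian whose norm is at most a fixed power of $g$ is an integral combination of modular correspondences, with degrees controlled by the norm. Norm one gives the modularity of automorphisms, which Dose, Lido and Mercuri proved for Cartan curves of large level. As an application, every non-zero proper abelian subvariety of the jacobian of $X_{\mathrm{ns}}^+(p)$ has exponent at least a fixed power of $p$.
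\end{abstract}

\maketitle

\section*{Introduction}

Let $\Gamma<\SL(\Z)$ be a congruence subgroup and let $X_\Gamma$ be its modular curve. An automorphism of $X_\Gamma$ is \emph{modular} if it comes from a M\"obius transformation. Kenku and Momose \cite{KM} showed that $X_0(n)$ has no other automorphisms when $n$ is large. Dose, Lido and Mercuri proved the same for all Cartan and Cartan-plus curves of level $n\ge10^{400}$ \cite[Theorem 5.8]{DLM22}. More recently they treated all geometrically connected curves $X_H$ of prime level $p>311$, and conjectured that large genus always suffices \cite{DLM26}.

These results describe only the smallest elements of the ring $\End(J_\Gamma)$ of geometric endomorphisms of the jacobian. Let $\dagger$ be the Rosati involution. For $\phi\in\End(J_\Gamma)$, the eigenvalues of $\phi^\dagger\phi$ on the tangent space are non-negative. We write $\|\phi\|^2$ for the largest one and $\|\phi\|_\av^2$ for their mean. By Torelli's theorem, the solutions of $\phi^\dagger\phi=1$ are the automorphisms of the curve, up to sign. The obvious endomorphisms of larger norm come from the \emph{modular correspondences}: a double coset $\Gamma\alpha\Gamma\subset\PGL$, made of $\deg\alpha$ cosets, gives an endomorphism $T_\alpha$. The modular automorphisms are those of degree one. Our main result is that there are no exceptional endomorphisms up to a power of the genus.

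\begin{namedtheorem}[Theorem \ref{main}]
There are effectively computable absolute constants $\delta>0$ and $g_0$ with the following property. Let $\Gamma<\SL(\Z)$ be any congruence subgroup of genus $g\ge g_0$, and let $\phi\in\End(J_\Gamma)$ satisfy $\|\phi\|\le g^\delta$. Then there is a unique finitely supported family of integers $m_\alpha$, indexed by the double cosets, such that
\[
\phi=\sum_\alpha m_\alpha T_\alpha\qquad\text{and}\qquad\Big|\sum_\alpha m_\alpha^2\deg\alpha-\|\phi\|_\av^2\Big|<\frac12 .
\]
\end{namedtheorem}

In particular this applies to Cartan curves of every type and every large level. The case $\phi^\dagger\phi=1$ is the statement conjectured in \cite{DLM26} (Corollary \ref{aut}). Larger norms give information that automorphisms do not see. Recall that the \emph{exponent} of an abelian subvariety of a jacobian is the exponent of its intersection with its orthogonal complement. Involutions of the curve account only for exponent $2$.

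\begin{namedtheorem}[Corollary \ref{expo}]
For every large prime $p$, each non-zero proper abelian subvariety of the jacobian of $X_{\mathrm{ns}}^+(p)$ has exponent greater than $p^\delta$.
\end{namedtheorem}

Earlier descriptions of $\End(J_\Gamma)$ are of a different kind. Mazur proved that $\End(J_0(p))$ is the Hecke ring \cite[II.9.5]{Maz}. Kani \cite{Kan} and Brunault \cite{Bru} express endomorphisms defined over $\Q$, or over abelian fields, as combinations of modular correspondences with rational coefficients. These results do not bound the degrees in terms of the norm, and so they do not determine the automorphisms.

Some bound on the norm is necessary (Remark \ref{sharp}). Our $\delta$ is small, and we do not determine the best exponent. We have not computed $g_0$, so we claim no numerical improvement of the threshold $10^{400}$.

The proof starts as in \cite{KM} and \cite{DLM22}: the CM part of the jacobian is small, which controls the field of definition of $\phi$ and makes $\phi$ compatible with Hecke operators. In \cite{DLM22} the cusps are then recognized by the multiplicities in their Hecke images. An endomorphism does not act on points, so that argument needs a substitute. We use the spectral gap to show that the integral kernel of $\phi$ is concentrated, as if $\phi$ were a correspondence of degree about $\|\phi\|^2$. An analytic version of the multiplicity criterion then shows that $\phi$ sends a neighbourhood of a cusp essentially to neighbourhoods of a few cusps. This approximates $\phi$ by a real combination of the $T_\alpha$. Intersection numbers of random loops show that the coefficients are nearly integers, and the gonality bound forces the remaining error to vanish.

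Section \ref{s1} concerns the hyperbolic geometry of modular curves of large level, and Section \ref{s2} contains the estimate for the kernel. Section \ref{s3} studies combinations of modular correspondences. Section \ref{s4} treats Hecke operators and fields of definition, and Section \ref{s5} treats the cusps. The results above are proved in Section \ref{s6}.

\section{Modular curves}\label{s1}

We may assume $-1\in\Gamma$, and we also write $\Gamma$ for its image in $\PGL$. Let $n$ be its level and $V$ its index in $\SL(\Z)$. Put $Y=\Gamma\backslash\HH$, $X=X_\Gamma$ and $J=J_\Gamma$, and let $\mu$ be the hyperbolic area. Some cusp has width exactly $n$ \cite{Lar}. After conjugating $\Gamma$, \emph{we assume that $\infty$ has width $n$}. In particular $n\le V\le n^3$. The gonality of $X$ is at least $7V/800$ \cite{Abr}, so $g\asymp V\asymp\mu(Y)$.

Throughout, $n$ is sufficiently large. The constants $\kappa,\kappa_0,\kappa_1,\dots$ are absolute and lie in $(0,1)$, and all constants are effective. We write $A\lle A'$ if $A\ll_\varepsilon n^\varepsilon A'$ for every $\varepsilon>0$. The divisor function is $d(\cdot)$. The \emph{total degree} of a set of double cosets is the sum of their degrees.

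For $x\in\SL(\Z)$ let $\sigma_x=x\smt w001$, where $w$ is the width of the cusp $x\infty$, and put $\hgt(z)=\max_x\im(\sigma_x^{-1}z)$. The hyperbolic disc $\DD(z)$ of centre $z$ and radius $1$ maps to $Y$ with multiplicity $O(1+\hgt z)$.

Let $\widehat\Gamma$ be the closure of $\Gamma$ in $\prod_{p\mid n}\SL(\Z_p)$. For $z\in\HH$, $r\ge1$ and a positive integer $t$ prime to $n$, define
\[
\Sigma(z,t,r)=\{\beta\in\SL(\Q)\cap\widehat\Gamma:\ t\beta\in\mathrm M_2(\Z),\ \dist(\beta z,z)\le r\}.
\]
These sets are closed under inversion, $\Sigma(z,t,r)\Sigma(z,t',r')\subset\Sigma(z,tt',r+r')$, and $\Sigma(z,1,r)\subset\Gamma$. The results of this section are in the spirit of \cite{ABB} and \cite{FL}.

\begin{lem}\label{marg}
There are $\kappa_0$ and a subgroup $\widehat\Gamma_0<\widehat\Gamma$ of index $\lle1$ such that, if $te^r\le n^{\kappa_0}$, the group generated by $\Sigma(z,t,r)\cap\widehat\Gamma_0$ is not Zariski dense in $\SL$.
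\end{lem}
\begin{proof}
If $p\ge7$ and $\Gamma$ surjects onto $\SL(\mathbb F_p)$, then its closure contains the factor $\SL(\Z_p)$ \cite[IV.3.4]{Ser}, so $p\nmid n$. By Dickson's classification, a proper subgroup of $\SL(\mathbb F_p)$ has a metabelian subgroup of index at most $60$. Put $\mathbf p=p$ for odd $p$ and $\mathbf p=4$ for $p=2$. It follows that there is a subgroup $\widehat\Gamma_0$ of index at most $\prod_{p\mid n}120\lle1$ whose second derived subgroup is trivial modulo $\mathbf p$ for all $p\mid n$. The elements of $\widehat\Gamma$ that are trivial modulo all these $\mathbf p$ form a product $\prod_p\widehat\Gamma_p$ of pro-$p$ groups.

Let $v=v(p)\ge2$ be the least valuation of $\Tr[\gamma_1,\gamma_2]-2$ for $\gamma_1,\gamma_2\in\widehat\Gamma_p$, and choose a pair attaining it. Put $Z_i=\log\gamma_i$, $Z_3=\gamma_1Z_2\gamma_1^{-1}$ and $Z=Z_1Z_2-Z_2Z_1$. We have $\gamma_i=c_i+s_iZ_i$ with units $c_i,s_i$. Hence $Z_1,Z_2,Z_3$ span the same lattice as $Z_1,Z_2,Z$. The determinant of the latter triple in $\mathfrak{sl}_2(\Z_p)$ is $\pm\det Z$, and $\Tr[\gamma_1,\gamma_2]-2=-s_1^2s_2^2\det Z$. So the lattice contains $p^v\mathfrak{sl}_2(\Z_p)$.

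If $\gamma\in\SL(\Z_p)$ is trivial modulo $p^j$ with $j\ge2v$, then $\log\gamma=\sum a_iZ_i$ with $p^{j-v}\mid a_i$. The element $\prod\exp(a_iZ_i)$ of $\widehat\Gamma_p$ is congruent to $\gamma$ modulo $p^{j+1}$. By successive approximation, $\gamma\in\widehat\Gamma_p$. Thus $q=\prod_{p\mid n}p^{v(p)}$ satisfies $n\mid q^2$.

The function
\[
W(\beta_1,\dots,\beta_8)=\Tr\big[[[\beta_1,\beta_2],[\beta_3,\beta_4]],[[\beta_5,\beta_6],[\beta_7,\beta_8]]\big]-2
\]
is divisible by $q$ on $\widehat\Gamma_0^8$. It is not identically zero on $\SL^8$, as a Schottky group shows. Its right translates span a space of some finite dimension $j_0$. Evaluate $W$ at words of length at most $j_0$ in $\Sigma(z,t,r)\cap\widehat\Gamma_0$. The value is rational, with denominator dividing $t^{O(1)}$ and absolute value $e^{O(r)}$. Since $q\ge\sqrt n$, it is zero if $\kappa_0$ is small.

We conclude by the escape argument of \cite{EMO}. The spans of the translates of $W$ by tuples of words of length at most $j$ increase with $j$, and are stationary from $j=j_0$ on. Hence $W$ vanishes on all tuples of words, and the group is not Zariski dense.
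\end{proof}

\begin{prop}\label{geom}
Let $\kappa=\kappa_0/3$.
\begin{enumerate}
\item The horoballs $\{\im\sigma_x^{-1}z>n^{-\kappa}\}$ based at distinct points of $\mathbb P^1(\Q)$ are disjoint. In particular $X$ has $O(Vn^{-\kappa})$ cusps.
\item If $te^r\le n^\kappa$ and $\hgt z\le(te^r)^{-16}$, then $\#\Sigma(z,t,r)\lle1$.
\end{enumerate}
\end{prop}
\begin{proof}
A translation by $a$ moves a point of imaginary part $y$ by the distance $s$ with $2\sinh(s/2)=|a|/y$. So if $z$ lies in two of the horoballs, then $\Sigma(z,1,3\kappa\log n)\cap\widehat\Gamma_0$ contains parabolic elements with different fixed points. This contradicts Lemma \ref{marg}. Each horoball has area $n^\kappa$ in $Y$, and (1) follows.

For (2), note that a subgroup of $\SL(\C)$ that is not Zariski dense has a triangularizable subgroup of index at most $60$. Apply the pigeonhole principle to the cosets of $\widehat\Gamma_0$, and then to the cosets of such a subgroup. We are reduced to bounding a triangularizable subset $\Sigma'$ of $\Sigma(z,t^4,4r)$.

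Suppose that $\Sigma'$ contains a non-semisimple element or two non-commuting elements. Then $\Sigma(z,t^{16},16r)$ contains a unipotent $\beta\ne1$. Its power $\beta^{t^{16}}$ lies in $\Gamma$, which forces $\hgt z\ge t^{-16}e^{-8r}$, contrary to hypothesis. So $\Sigma'$ lies in a quadratic \'etale $\Q$-algebra. The elements of $t^4\Sigma'$ are integers of this algebra of norm $t^8$, with eigenvalues of modulus $t^4e^{O(r)}$. Counting ideals and units gives $\#\Sigma'\ll r\,d(t^8)\lle1$.
\end{proof}

\begin{prop}\label{thin}
Let $\mathcal D\subset\PGL$ be a union of double cosets of total degree $Q$, and let $F_r(z)$ be the number of $h\in\mathcal D\setminus\{1\}$ with $\dist(hz,z)\le r$. For $\kappa_1=\kappa/102$ and $r=\kappa_1\log n$,
\[
\int_{\{z\in Y:\ \hgt z\le\log n\}}F_r\,d\mu\ll QVn^{-\kappa_1/2}.
\]
\end{prop}
\begin{proof}
Comparing elements of the same coset gives $F_{3r}(z)\le Q\,\#\Sigma(z,1,6r)$. This is $\lle Q$ where $\hgt z\le e^{-96r}$. The region $e^{-96r}<\hgt z\le e^r\log n$ has area $O(Vn^{-\kappa}e^{96r})$. There the elements of $\Sigma(z,1,6r)$ fix the nearby cusp, by Proposition \ref{geom}(1), so their number is $\lle e^{4r}$. Therefore
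\[
\int_{\hgt\le e^r\log n}F_{3r}\,d\mu\lle QV .
\]

Unfold this integral and the one in the statement as sums over the $\Gamma$-conjugacy classes of elements $h$. Each term is the area of a region in $\Gamma_h\backslash\HH$, where the centralizer $\Gamma_h$ is cyclic. The region for $F_{3r}$ contains the $r$-neighbourhood of the region for $F_r$. Passing to the $r$-neighbourhood multiplies area by at least $e^r$. Indeed, an infinite $\Gamma_h$ fixes a boundary point, say $\infty$, and commutes with $s+iy\mapsto s+ie^{-r}y$. This map moves points by $r$ and multiplies areas by $e^r$. For finite $\Gamma_h$, use the same map in $\HH$. So the integral in the statement is $\lle e^{-r}QV$.
\end{proof}

\section{Jacobians and cusp forms}\label{s2}

Let $\cS=S_2(\Gamma)$, with $\langle f,h\rangle=\int_Yf\bar h\,dx\,dy$. Put $|f|(z)=\im(z)|f(z)|$, and let $\|f\|_p$ be the norm of this function in $L^p(Y,\mu)$. For $\alpha\in\PGL$ put $(f|\alpha)(z)=\alpha'(z)f(\alpha z)$. Define $b_m(f,x)\in\C$ and $P_{m,x},K_z\in\cS$ by
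\[
f|\sigma_x=\sum_{m\ge1}\sqrt m\,b_m(f,x)e^{2\pi imz},\qquad\langle f,P_{m,x}\rangle=b_m(f,x),\qquad\langle f,K_z\rangle=\im(z)f(z).
\]
Fix representatives $\mathcal C\subset\SL(\Z)$ of the cusps, and let $A_c\subset Y$ be the images of the horoballs of Proposition \ref{geom}. The mean value property, Parseval's formula and the integral formula for Fourier coefficients give
\begin{align}
|f|(z)&\ll\int_{\DD(z)}|f|\,d\mu,\label{mean}\\
\int_{\hgt>y_0}f\bar h\,dx\,dy&=\frac1{4\pi}\sum_{c\in\mathcal C}\sum_{m\ge1}e^{-4\pi my_0}\,b_m(f,c)\overline{b_m(h,c)}&&(y_0\ge n^{-\kappa}),\label{pars}\\
|b_m(f,c)|&\ll m^{-1/2}\int_{A_c}|f|\,d\mu&&(m\le n^\kappa).\label{coef}
\end{align}
By \eqref{mean} and \eqref{pars}, $\|K_z\|_2\ll e^{-\hgt z}$. Hence $|K_z|(w)=|K_w|(z)\ll1$ and $\|f\|_\infty\ll\|f\|_1$.

A path $\gamma$ defines $v_\gamma\in\cS$ by $\langle f,v_\gamma\rangle=\int_\gamma f\,dz$. The integral cycles on $X$ give a lattice $\Lambda\subset\cS$, on which $\im\langle\cdot,\cdot\rangle$ is the intersection form up to sign. We identify $\End(J)$ with the ring of $\C$-linear operators on $\cS$ preserving $\Lambda$. Then $\phi^\dagger$ is the adjoint $\phi^*$ and $\|\phi\|$ is the operator norm. For arbitrary operators on $\cS$ put
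\[
(S,S')=\frac{\Tr(SS'^*)}g,\qquad\|S\|_\av^2=(S,S),\qquad\|S\|_\Sch=\sup_z\max\big(\|SK_z\|_1,\|S^*K_z\|_1\big).
\]
If $0\ne\phi\in\End(J)$, twice the theta divisor pulls back along $X\to J\xrightarrow{\phi}J$ to a base point free divisor class of degree $2\Tr(\phi^*\phi)>0$. The gonality bound therefore gives
\begin{equation}\label{gap}
\|\phi\|_\av\gg1\qquad\text{for }0\ne\phi\in\End(J).
\end{equation}

We shall use Selberg's theorem \cite{Sel} that the Laplacian of $Y$ satisfies $\Delta\ge3/16$ on functions of mean zero.

\begin{lem}\label{berg}
We have $\|K_z\|_1\ll\log n$. If $\hgt z\le1$ and $w$ has distance at least $r$ from $z$ in $Y$, then $|K_z|(w)\ll e^{-r/6}$.
\end{lem}
\begin{proof}
We may assume $\hgt z\le n$, since otherwise $\|K_z\|_2\ll e^{-n}$. By the mean value property, $K_z$ is the orthogonal projection to $\cS$ of the sum $\eta$ of the $\Gamma$-translates of a standard smooth bump of weight $2$ supported in $\DD(z)$. The equation $\bar\partial\partial u=\bar\partial(\eta\,dw)$ reads $\Delta u=F$, where $F$ has mean zero and is the sum of the translates of a bounded function supported in $\DD(z)$. Thus $\|F\|_1\ll1$ and $\|F\|_2^2\ll1+\hgt z$.

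Take $u=\int_0^\infty e^{-t\Delta}F\,dt$. The form $\eta\,dw-\partial u$ is holomorphic and square integrable, and $\partial u$ is orthogonal to $\cS$. So this form is $K_z\,dw$. From
\[
\|e^{-t\Delta}F\|_1\le\min\big(\|F\|_1,\ \mu(Y)^{1/2}e^{-3t/16}\|F\|_2\big)
\]
we get $\|u\|_1\ll\log n$. The first claim follows by integrating the interior estimate
\[
|\nabla u|(w)\ll\int_{\DD(w)}|u|\,d\mu+\sup_{\DD(w)}|F| .
\]

For the second claim we may assume $r\ge3$ and $\hgt w\le r$. By the Davies--Gaffney inequality \cite{Dav}, the $L^2$-norm of $e^{-t\Delta}F$ on the image of $\DD(w)$ is at most $e^{-(r-2)^2/4t}\|F\|_2$. It is also at most $e^{-3t/16}\|F\|_2$. So the norm of $u$ there is $O(e^{-r/5})$, and the interior estimate gives $|K_z|(w)\ll\sqrt r\,e^{-r/5}$.
\end{proof}

The next lemma says that the elements of $\Lambda$ behave like integer-valued functions, whose $L^1$-norm is at most the square of their $L^2$-norm. See \cite{BD} for other comparisons between these norms on cohomology.

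\begin{lem}\label{latt}
For $v\in\Lambda$ we have $\|v\|_1\ll\|v\|_2^2\log n$.
\end{lem}
\begin{proof}
The form $\im(v\,dz)$ has integral periods, so $F=\exp(2\pi i\int\im(v\,dz))$ is a function on $X$. It satisfies $|F|=1$ and $\partial F=\pi Fv\,dz$. If $F_0$ is its mean, Selberg's theorem gives $\|F-F_0\|_2\ll\|v\|_2$. Since $\partial F$ is orthogonal to $\cS$, the form $v$ is the orthogonal projection of $(\bar F-\bar F_0)Fv$, which has $L^1$-norm $O(\|v\|_2^2)$. By Lemma \ref{berg}, the projection multiplies $L^1$-norms by $O(\log n)$.
\end{proof}

\begin{prop}\label{schur}
For $\phi\in\End(J)$ we have $\|\phi\|_\Sch\ll\|\phi\|^2\log^3n$.
\end{prop}
\begin{proof}
We may assume $\phi\ne0$, so that $\|\phi\|\gg1$. Since $\phi^*\in\End(J)$, it suffices to bound $\|\phi K_z\|_1$, and we may assume $\hgt z\le n$. Let $\Phi(w)=\phi v_\gamma$, where $\gamma$ is a path in $\HH$ from $i$ to $w$. The map $\Phi$ is antiholomorphic, and $O(\|\phi\|)$-Lipschitz for the $L^2$-norm. Its values at $\Gamma$-equivalent points differ by elements of $\Lambda$. Since $\phi K_z=\im(z)\,\partial\Phi/\partial\bar z$, by Cauchy's formula it suffices to bound $\|\Phi(z')-\Phi(z)\|_1$ for $z'\in\DD(z)$.

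Start a Brownian motion at a uniformly distributed point of $\DD(z)$, and let $w$ be its position at time $t=C\log n$. Define $w'$ in the same way from $z'$. For large $C$, Selberg's theorem shows that the images of $w$ and $w'$ in $Y$ are within $n^{-5}$ of the uniform distribution in total variation. So we can couple them in such a way that $w'\in\Gamma w$ outside an event of probability $2n^{-5}$.

Put $v=\Phi(w')-\Phi(w)$. Harmonicity gives $\EE v=\Phi(z')-\Phi(z)$, and the Lipschitz bound gives $\EE\|v\|_2^2\ll\|\phi\|^2t^2$. Apply Lemma \ref{latt} when $w'\in\Gamma w$, and the Cauchy--Schwarz inequality otherwise. We obtain
\[
\EE\|v\|_1\ll\|\phi\|^2t^2\log n+(Vn^{-5})^{1/2}\|\phi\|t\ll\|\phi\|^2\log^3n.\qedhere
\]
\end{proof}

\section{Modular correspondences}\label{s3}

For $\alpha\in\PGL$ put $T_\alpha f=\sum_{\Gamma\beta\subset\Gamma\alpha\Gamma}f|\beta$ and $\Theta_\alpha=T_\alpha/\deg\alpha$. A double coset has as many left cosets as right cosets. We have $T_\alpha^*=T_{\alpha^{-1}}$ and $T_\alpha^*v_\gamma=\sum_\beta v_{\beta\gamma}$, so $T_\alpha\in\End(J)$. Moreover $\|\Theta_\alpha\|\le1$, and $\|\Theta_\alpha\|_\Sch\ll\log n$ by Lemma \ref{berg}.

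\begin{prop}\label{orth}
Let $\kappa_2=\kappa_1/6$. Up to an error $O(n^{-\kappa_2})$, the product $(\Theta_\alpha,\Theta_{\alpha'})$ equals $1/\deg\alpha$ if the double cosets coincide and $0$ otherwise. Consequently, for a set of double cosets of total degree $Q$,
\begin{equation}\label{riesz}
\Big\|\sum c_\alpha T_\alpha\Big\|_\av^2=\big(1+O(Qn^{-\kappa_2})\big)\sum|c_\alpha|^2\deg\alpha .
\end{equation}
\end{prop}
\begin{proof}
The operator $\Theta_\alpha\Theta_{\alpha'}^*$ is a convex combination of operators $\Theta_h$, in which the trivial double coset has weight $1/\deg\alpha$ or $0$ respectively. So it suffices to show that $\Tr T_h\ll Vn^{-\kappa_2}\deg h$ for $h\notin\Gamma$. We have
\[
|\Tr T_h|\le\int_Y\ \sum_{\Gamma\beta\subset\Gamma h\Gamma}|K_z|(\beta z)\,d\mu(z).
\]
The region $\hgt z>1$ has area $O(Vn^{-\kappa})$. In its complement, use Proposition \ref{thin} for the terms with $\beta z$ within $\kappa_1\log n$ of $z$ in $Y$, and Lemma \ref{berg} for the others. Finally, \eqref{riesz} follows from $(\sum|c_\alpha|\deg\alpha)^2\le Q\sum|c_\alpha|^2\deg\alpha$.
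\end{proof}

\begin{lem}\label{row}
Let $\alpha\in\PGL$ and put $\alpha_j(z)=\alpha(z+j)$. Every operator $S$ on $\cS$ satisfies
\[
\sum_{j=0}^{n-1}|(\Theta_{\alpha_j},S)|\ll\|S\|_\Sch\log n .
\]
\end{lem}
\begin{proof}
Take means over $\Gamma'\backslash\HH$ for a sufficiently small congruence subgroup $\Gamma'$. Summing $\langle\Theta_{\alpha_j}f,Sf\rangle$ over an orthonormal basis bounds $|(\Theta_{\alpha_j},S)|$ by a constant times the mean of $|SK_{\alpha_jz}|(z)$. This is also the mean of $|SK_{\alpha z}|(z-j)$.

Since $\infty$ has width $n$, the translations by $-j$ lie in distinct cosets of $\Gamma$ in $\SL(\Z)$. Put $y(z)=\max_{x\in\SL(\Z)}\im xz$. Then \eqref{mean} gives $\sum_j|f|(z-j)\ll\min(n,y(z))\|f\|_1$ for $f\in\cS$. The mean of $\min(n,y(z))$ is $O(\log n)$.
\end{proof}

\begin{prop}\label{integ}
There is $\kappa_3$ with the following property. Suppose that $\phi\in\End(J)$ equals $\sum c_\alpha T_\alpha+E$, where the $c_\alpha$ are real and the double cosets have total degree $Q\le n^{\kappa_3}$. Then every $c_\alpha$ is within $O(\|E\|_\av\log^2n)$ of an integer.
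\end{prop}
\begin{proof}
Fix one of the double cosets, say that of $\alpha_0$. We construct $v,v'\in\Lambda$ such that $\im\langle v',T_\alpha^*v\rangle$ is $\pm1$ for $\alpha_0$ and $0$ for the other double cosets, and
\begin{equation}\label{loops}
\|v'\|_2\ll\log n,\qquad\|E^*v\|_2\ll\|E\|_\av\log n .
\end{equation}
This suffices, because $\im\langle\phi v',v\rangle=\pm c_{\alpha_0}+\im\langle v',E^*v\rangle$ is an integer.

\emph{The paths.} The commutator subgroup $\mathbb F$ of $\mathrm{PSL}_2(\Z)$ is a congruence subgroup of index $6$, and $\mathbb F\backslash\HH$ is a punctured torus. Fix two smooth simple loops on it that cross once, transversally. They give free generators $a,b$ of $\mathbb F$, and their preimage in $\HH$ is the Cayley tree, with vertex set $\mathbb Fz_0$. Put
\[
\Gamma'=\mathbb F\cap\Gamma\cap\alpha_0^{-1}\Gamma\alpha_0,\qquad\mathcal D=\bigcup_\alpha\alpha_0^{-1}\Gamma\alpha\Gamma .
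\]
The set $\mathcal D$ contains $\Gamma$ and $\alpha_0^{-1}\Gamma\alpha_0$. On either side, it is a union of $O(Q^2)$ cosets of $\Gamma'$. Choose an integer $r\asymp\log n$ such that any $r$ edges of the tree have total length at most $\frac13\kappa_1\log n$.

Choose $x$ uniformly in a set of representatives of $\Gamma'\backslash\mathbb F$. From $xz_0$ start four walks on the tree, one in each direction $a^{\pm1},b^{\pm1}$. Each follows a uniformly random reduced word of length $r$ beginning with that letter, and then takes $C\log n$ steps of the lazy simple random walk. By Selberg's theorem the Schreier graphs $\Gamma'\backslash\mathbb F$ are uniform expanders \cite[Chapter 4]{Lub}. So, for large $C$, each endpoint is within $1/100$ of uniform modulo $\Gamma'$.

Given $x$, couple the walks for $a$ and $a^{-1}$ so that their endpoints are $\Gamma'$-equivalent with probability at least $0.98$. Independently, do the same for $b$ and $b^{-1}$. Joining the walks of each pair gives two paths $\gamma,\gamma'$, which cross at $xz_0$.

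\emph{Their intersections.} Apply Proposition \ref{thin} to $\Gamma\mathcal D$ and to small discs around the points $xz_0$. Outside an event of probability $O(Q^2n^{-\kappa_1/2})$, no element of $\mathcal D\setminus\{1\}$ moves $xz_0$ by at most $\frac23\kappa_1\log n$. For such $x$, the reduced words of length $r$ end at vertices that are distinct modulo $\Gamma'$. So at every time $\ge r$, a walk is at any given vertex modulo $\Gamma'$ with probability at most $3^{1-r}$.

For each edge, the edges meeting its translates by $\mathcal D$ or $\mathcal D^{-1}$ fall into $O(Q^2)$ classes modulo $\Gamma'$. The paths $\gamma,\gamma'$ are independent given $x$. Hence, outside a further event of probability $O(Q^23^{-r}\log^2n)$, every relation $hp=p'$ with $h\in\mathcal D$, $p\in\gamma$ and $p'\in\gamma'$ involves only the first $r$ steps of the walks. By the condition on $x$, it then has $h=1$, and so it is the crossing at $xz_0$. Both exceptional probabilities tend to $0$ if $\kappa_3$ is small.

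When these conditions hold and the endpoints match, $\gamma$ and $\alpha_0\gamma'$ are cycles on $X$. Put $v=v_\gamma$ and $v'=v_{\alpha_0\gamma'}$. The cycle $\sum_{\Gamma\beta\subset\Gamma\alpha\Gamma}\beta\gamma$ is disjoint from $\alpha_0\gamma'$ unless the double coset is that of $\alpha_0$. In that case they meet once, transversally, at a non-elliptic point. This gives the required intersection numbers.

\emph{Their norms.} The first bound in \eqref{loops} holds because $\gamma'$ has length $O(\log n)$. At each time, the position of a walk is uniform in $\Gamma'\backslash\mathbb F$, and so has density at most $6$ in $\Gamma\backslash\SL(\Z)$. For $z$ in a fixed compact set and an orthonormal basis $\{f\}$, \eqref{mean} gives
\[
\frac1V\sum_{x\in\Gamma\backslash\SL(\Z)}\|E^*K_{xz}\|_2^2=\frac1V\sum_f\sum_x|Ef|(xz)^2\ll\|E\|_\av^2 .
\]
Summing over the steps gives $\EE\|E^*v_\gamma\|_2\ll\|E\|_\av\log n$. By Markov's inequality, all our requirements hold together with positive probability.
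\end{proof}

\section{Hecke operators and field of definition}\label{s4}

Let $G=\mathrm{GL}_2(\Z/4n\Z)$, let $H<G$ be the image of $\Gamma$, and put $\mathcal U=(\Z/4n\Z)^\times$ and $\iota_u=\smt100u$. Let $\tilde X$ be the modular curve over $\Q$ attached to $H$. Its non-cuspidal complex points are the pairs $(x,z)\in H\backslash G\times\HH$, modulo $(x\gamma,z)\sim(x,\gamma z)$ for $\gamma\in\SL(\Z)$. The points $(\iota_u,z)$ form a component $X_u$. These components are the Galois conjugates of $X=X_1$, which is defined over $\Q(\zeta_{4n})$.

Each $X_u$ has level $n$, index $V$ and width $n$ at $\infty$, so the previous sections apply to it. Its cusps are represented by the $c\iota_u$ with $c\in\mathcal C$. We extend our notation to $\tilde\cS=\bigoplus_u\cS_u$, the space of families $(f_x)$ of cusp forms with $f_{x\gamma}=f_x|\gamma$.

For $t$ prime to $2n$, let $\mathcal M_t$ be the set of integral matrices of determinant $t$, and put
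\[
(\mathsf T_tf)_x=\sum_{\beta\in\SL(\Z)\backslash\mathcal M_t}f_{x\beta^{-1}}|\beta,\qquad\tau_t=t^{-1/2}\,\mathsf T_t^* .
\]
These are commuting normal operators. The usual computation with upper triangular representatives gives
\begin{equation}\label{hecke}
P_{mt,x}=\tau_tP_{m,x\iota_t}\quad\text{if }(m,t)=1,\qquad\tau_\ell^*\tau_\ell=1+\langle\ell\rangle\tau_{\ell^2}\quad\text{for primes }\ell\nmid2n,
\end{equation}
where the diamond operator $\langle\ell\rangle$ multiplies $x$ by a scalar.

We recall some standard facts. There are decompositions $\tilde\cS=\bigoplus\pi^H$ and $H^1(\tilde X_{\bar\Q},\bar\Q_p)=\bigoplus\pi^H\otimes\rho_\pi$ over the cuspidal automorphic representations of weight $2$. The Galois representations $\rho_\pi$ are irreducible and pairwise non-isomorphic, and the Hecke operators are scalar on each summand. Hence every endomorphism of the jacobian of $\tilde X$ defined over $\Q$ commutes with the $\tau_t$. The eigenvalues of $\tau_t$ are normalized Hecke eigenvalues of newforms of level dividing $16n^2$. Deligne's bound and Rankin--Selberg theory \cite[\S5.12]{IK} therefore give, uniformly in $L\ge1$,
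\begin{equation}\label{RS}
\sum_{t\le L,\ (t,2n)=1}\|\tau_tf\|_2^2\lle L\|f\|_2^2 .
\end{equation}

Write $J\sim J^{\mathrm N}\times J^{\mathrm C}$, where $J^{\mathrm C}$ comes from the newforms with complex multiplication and $J^{\mathrm N}$ from the others. There are no non-zero homomorphisms between these two parts.

\begin{prop}\label{cm}
There is $\kappa_4$ such that $\dim J^{\mathrm C}\ll gn^{-\kappa_4}$.
\end{prop}
\begin{proof}
The ratio $\dim J^{\mathrm C}/g$ is the proportion of CM forms in $\tilde\cS$. Their fields are unramified outside $2n$, so there are $\lle1$ such fields. Fix one, with discriminant $D$ and character $\chi$, and let $\Pi$ be the orthogonal projection of $\tilde\cS$ onto the corresponding forms. Put $\upsilon_\ell=\tau_\ell^*\tau_\ell-1$. We claim that
\[
\Tr(\Pi\upsilon_\ell)=\chi(\ell)\Tr\Pi
\]
if $\ell\nmid2n$ is inert or satisfies $4\ell^2<|D|$.

In the inert case $\tau_\ell\Pi=0$. If $\ell=\mathfrak l\bar{\mathfrak l}$, the eigenvalue of $\upsilon_\ell$ on the forms attached to a Gr\"ossencharacter $\lambda$ is $1+2\operatorname{Re}\lambda(\mathfrak l/\bar{\mathfrak l})$. Multiplying $\lambda$ by a character of the class group does not change $\dim\pi^H$. Indeed, it twists the local component at a non-split prime by an unramified character, and at a split prime it multiplies the inducing characters by unramified ones. If $4\ell^2<|D|$, the ideal $\mathfrak l/\bar{\mathfrak l}$ is not principal, so averaging over class group characters proves the claim.

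Let $\mathcal P$ be the set of these primes up to $n^{\kappa_2/4}$. It has at least $n^{\kappa'}$ elements for some absolute $\kappa'>0$. If $|D|$ is below a small power of $n$, this follows from the quantitative Linnik theorem \cite[Corollary 18.8]{IK}. Otherwise the primes with $4\ell^2<|D|$ suffice.

On each $\cS_u$, the operator $\ell\upsilon_\ell-1$ is a sum of distinct $T_\alpha$ of total degree $\ell^2+\ell$, with $\alpha$ primitive of determinant $\ell^2$. By \eqref{riesz}, the self-adjoint operator $S=\sum_{\mathcal P}\chi(\ell)\upsilon_\ell$ satisfies $\Tr S^2\ll\#\mathcal P\dim\tilde\cS$. Since $\Tr(\Pi S)=\#\mathcal P\Tr\Pi$, the Cauchy--Schwarz inequality gives $\Tr\Pi\ll\dim\tilde\cS/\#\mathcal P$.
\end{proof}

Part (2) of the next result plays the role of \cite[Lemma 1.4]{KM} and \cite[Lemma 4.1]{DLM22}.

\begin{prop}\label{field}
Let $\phi\in\End(J)$.
\begin{enumerate}
\item We have $|\im\Tr\phi|\ll\|\phi\|gn^{-\kappa_4}$.
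\item If $\|\phi\|\le n^{\kappa_4/3}$, then $\phi$ is defined over $\Q(\zeta_{4n})$.
\end{enumerate}
\end{prop}
\begin{proof}
The centre of $\End(J^{\mathrm N})\otimes\Q$ is a product of totally real fields \cite[\S5]{Rib80}. So the trace of $\phi$ on the non-CM part of $\cS$ is real, and (1) follows from Proposition \ref{cm}.

Over $\Q(\zeta_{4n})$, the curve $X$ is covered by the curve of $\Gamma_0(n^2)\cap\Gamma_1(n)$. Fix $p\mid n$, and let $\rho,\rho'$ be the $p$-adic representations of two non-CM newforms occurring in the latter curve. They remain irreducible on open subgroups \cite[\S4]{Rib77}. Hence the maps $\rho\to\rho'$ that commute with some open subgroup form at most a line. Galois acts on such a line through a character $\chi$ of finite order, unramified outside $n$. Comparing determinants shows that $\chi^2$ has conductor dividing $n$, so $\chi$ has conductor dividing $4n$. Thus $\End(J^{\mathrm N})$ is defined over $\Q(\zeta_{4n})$.

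Let $\phi'$ be a conjugate of $\phi$ over this field. Then $\|\phi'\|=\|\phi\|$, and $\phi'-\phi$ kills $J^{\mathrm N}$. So $\|\phi'-\phi\|_\av^2\ll\|\phi\|^2n^{-\kappa_4}$, and \eqref{gap} gives $\phi'=\phi$.
\end{proof}

\section{Action on the cusps}\label{s5}

In this section $B=n^\vartheta$, where $\vartheta>0$ is fixed and sufficiently small, and $\phi\in\End(J)$ satisfies $\|\phi\|\le B$. Implied constants may depend on $\vartheta$, but the exponents in $B^{O(1)}$ are absolute.

By Proposition \ref{field}, the Galois conjugates $\phi_u$ of $\phi$ form an endomorphism of the jacobian of $\tilde X$ defined over $\Q$. Let $\psi$ be its adjoint. Then $\psi$ preserves each $\cS_u$ and commutes with the $\tau_t$. Moreover $\|\psi\|\le B$, and $\|\psi\|_\Sch\lle B^2$ by Proposition \ref{schur}.

From now on $k,k'$ denote positive integers whose prime factors divide $2n$, and $t,t'$ denote positive integers prime to $2n$. For each $\varepsilon>0$ we have $\sum_kk^{-\varepsilon}\lle1$. In particular there are $\lle1$ values $k\le n^{O(1)}$. We write $\EE_u$ for the mean over $\mathcal U$, and put
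\[
M=B^{14},\qquad y_0=(4e^4M^2)^{-16},\qquad D=M/y_0,\qquad h_{k,u}=\psi P_{k,\iota_u}.
\]
For $1\le T\le n^\kappa/3$ define the function
\[
\rho_{T,u}=\int_0^1|\psi K_{z(s)}|\,ds,\qquad z(s)=\big(\iota_u,\,n(s+i/T)\big).
\]
Then
\begin{equation}\label{rho}
|\psi P_{m,\iota_u}|\ll\sqrt T\,\rho_{T,u}\quad(T\le m\le2T),\qquad\|\rho_{T,u}\|_1\lle B^2,\qquad\|\rho_{T,u}\|_\infty\lle B^2/T .
\end{equation}
The first bound is the integral formula for Fourier coefficients, and the second is immediate. For the third, write $|\psi K_z|(w)=|\psi^*K_w|(z)$ and apply \eqref{mean}, noting that the unit neighbourhood of the horocycle is embedded. In particular $\|h_{k,u}\|_1\lle B^2\sqrt k$ for $k\le M$.

The next lemma is our substitute for the multiplicity criterion of \cite[Theorem 2.4]{DLM22}. The use of the relation between $\tau_\ell$ and $\tau_{\ell^2}$ together with a count of matrices comes from the amplification method \cite{IS}.

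\begin{lem}\label{far}
For $k\le M$ we have $\displaystyle\EE_u\int_{\hgt\le y_0}|h_{k,u}|^2\,d\mu\lle B^{-3}\sqrt k$.
\end{lem}
\begin{proof}
For points $w=(x,w_0)$ and $z=(x',z_0)$, let $N_t(w,z)$ be the number of $\beta\in\mathcal M_t$ with $x\beta^{-1}=x'$ and $\dist(\beta w_0,z_0)\le1$. By \eqref{mean},
\[
|\langle f,\tau_tK_w\rangle|\ll t^{-1/2}\int|f|(z)N_t(w,z)\,d\mu(z).
\]
Suppose $\hgt w\le y_0$ and $t\le4M^2$. Then $N_t(w,z)\lle1$, even if the radius $1$ is replaced by $2$. Indeed, for two such matrices, $\beta_1^{-1}\beta_2$ lies in the set $\Sigma(w_0,t,4)$ attached to the stabilizer of $x$, and Proposition \ref{geom}(2) applies.

Let $\epsilon_u$ be the maximum of $|h_{k,u}|$ on $\{\hgt\le y_0\}$, attained at $w_u$. Let $\ell$ range over the primes in $(M,2M]$ not dividing $n$. Fix $u$ and put $\nu=\sum_\ell N_\ell(w_{u\ell},\cdot)$. Each diagonal term of $\int\nu^2$ is $\lle M$. For $\ell\ne\ell'$, a pair in $\SL(\Z)\backslash(\mathcal M_\ell\times\mathcal M_{\ell'})$ is determined by $\ell'\beta'^{-1}\beta\in\mathcal M_{\ell\ell'}$. So each off-diagonal term is $\lle1$, by the count with radius $2$. Hence $\|\nu\|_2\lle M$.

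By \eqref{hecke}, with $w=w_{u\ell}$,
\[
\langle h_{k,u\ell},K_w\rangle=\langle\psi P_{k\ell,\iota_u},\tau_\ell K_w\rangle-\langle h_{k,u\ell},\langle\ell\rangle\tau_{\ell^2}K_w\rangle .
\]
The last term is $\lle B^2\sqrt k/M$. By \eqref{rho}, all the forms $\psi P_{k\ell,\iota_u}$ are dominated by the single function $\sqrt{kM}\,\rho_{kM,u}$, which has $L^2$-norm $\lle B^2$. Therefore
\[
\sum_\ell\epsilon_{u\ell}\lle B^2M^{-1/2}\|\nu\|_2+B^2\sqrt k\lle B^2\sqrt M .
\]
Averaging over $u$ gives $\EE_u\epsilon_u\lle B^2M^{-1/2}=B^{-5}$. The integral in the statement is at most $\epsilon_u\|h_{k,u}\|_1$.
\end{proof}

\begin{prop}\label{few}
There are a set $\mathcal C_0\subset\mathcal C$ with $B^{O(1)}$ elements and numbers $a_{k,u}(m,c)\ll B$ such that, for all $k\le M$,
\[
h_{k,u}=\sum_{m\le D}\sum_{c\in\mathcal C_0}a_{k,u}(m,c)P_{m,c\iota_u}+E_{k,u},\qquad\EE_u\|E_{k,u}\|_2^2\lle B^{-3}\sqrt k .
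\]
\end{prop}
\begin{proof}
Put $a_{k,u}(m,c)=\frac1{4\pi}e^{-4\pi my_0}b_m(h_{k,u},c\iota_u)$. By \eqref{pars}, the sum over all $m$ and all $c\in\mathcal C$ is the orthogonal projection of the restriction of $h_{k,u}$ to $\{\hgt>y_0\}$. Lemma \ref{far} bounds its difference from $h_{k,u}$. By \eqref{pars} at height $y_0/2$, the terms with $m>D$ have total norm $O(Be^{-M})$. By \eqref{pars} at height $1/D$, any sum over $m\le D$ satisfies $\|\sum a(m,c)P_{m,c\iota_u}\|_2^2\ll\sum|a(m,c)|^2$, and $\sum|a_{k,u}(m,c)|^2\ll B^2$. It remains to discard most cusps.

Put $\eta=B^{-5}D^{-1}$, and for $c\in\mathcal C$ let
\[
\mathcal R_c=\{u\in\mathcal U:\ |b_m(h_{k,u},c\iota_u)|\ge\eta\text{ for some }k\le M,\ m\le D\}.
\]
For a given $u$, the cusps with $u\notin\mathcal R_c$ may be discarded. Indeed, by \eqref{coef} they contribute $\ll\eta\sqrt D\,\|h_{k,u}\|_1\lle B^{-3}\sqrt k$ to $\sum|a_{k,u}(m,c)|^2$.

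Fix an integer $j>5/\kappa$. Put $L=\frac12(4n)^{1/j}$, and let $\mathcal P\subset\mathcal U$ consist of the primes in $(L,2L]$ not dividing $n$. For small $\vartheta$ we have $L>B^{10}DM$ and $4L^2D<n^\kappa$. For $\ell\in\mathcal P$ and $m\le D$, \eqref{hecke} gives
\[
b_{m\ell}(\psi P_{k\ell,\iota_u},c\iota_u)=b_m(h_{k,u\ell},c\iota_{u\ell})+b_{m\ell^2}(h_{k,u\ell},x)
\]
for some $x$. By \eqref{coef}, the last term is at most $\eta/2$ in modulus. By \eqref{coef} and \eqref{rho}, the left side is $\ll\sqrt k\int_{A_{c\iota_u}}\rho_{kL,u}\,d\mu$, a bound independent of $\ell$ and $m$.

The horoballs are disjoint and $\|\rho_{kL,u}\|_1\lle B^2$. So for each $u$ there are at most $A=B^{O(1)}$ cusps $c$ with $u\in\mathcal R_c\mathcal P^{-1}$. In other words,
\[
\sum_c\#(\mathcal R_c\mathcal P^{-1})\le A\,\#\mathcal U .
\]
Let $\mathcal C_0$ consist of the $c$ with $0<\#(\mathcal R_c\mathcal P^{-1})\le B^5A\,\#\mathcal R_c$. The remaining sets $\mathcal R_c$ cover a proportion at most $B^{-5}$ of $\mathcal U$. So discarding those cusps adds $O(B^{-3})$ to the mean square error.

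For $c\in\mathcal C_0$, Pl\"unnecke's inequality \cite[\S6.5]{TV} gives $\#(\mathcal P^j)\le(B^5A)^j\,\#\mathcal R_c$. Products of $j$ of our primes are at most $4n$, so unique factorization gives $n\lle\#(\mathcal P^j)$. Thus $\#\mathcal R_c\ge nB^{-O(1)}$, and hence $\#\mathcal C_0\le B^{O(1)}$.
\end{proof}

\begin{prop}\label{approx}
For at least two thirds of the $u\in\mathcal U$, there are $U=B^{O(1)}$, elements $\alpha^{(\nu)}\in\PGL$ for $\nu\le U$, and complex numbers $\xi_{\nu,j}$ with $\sum|\xi_{\nu,j}|^2\le U^2$, such that
\[
\Big\|\phi_u-\sum_{\nu\le U}\sum_{j=0}^{n-1}\xi_{\nu,j}\,\Theta_{\alpha^{(\nu)}_j}\Big\|_\av^2\lle B^{-3},\qquad\text{where }\alpha^{(\nu)}_j(z)=\alpha^{(\nu)}(z+j).
\]
\end{prop}
\begin{proof}
For $k>M$ put $a_{k,u}=0$ and $E_{k,u}=h_{k,u}$. The strip $[0,n]\times[n/k,\infty)$ covers each point of $X_u$ at most $O(1+k/n)$ times, so $\|P_{k,\iota_u}\|_2^2\ll1+k/n$. Also, $f(nz)$ has level $\Gamma_1(n^2)$ for $f\in\cS_u$. Deligne's bound, in the form valid for arbitrary cusp forms \cite{SY}, thus gives $\|P_{k,\iota_u}\|_2\ll n^{O(1)}d(k)$. Use the first bound up to a large power of $n$ and the second beyond it. Together with Proposition \ref{few}, this gives
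\begin{equation}\label{err}
\sum_k\frac1k\,\EE_u\|E_{k,u}\|_2^2\lle B^{-3}.
\end{equation}

Every positive integer is uniquely a product $kt$. By \eqref{hecke}, we have $\psi P_{kt,\iota_u}=\tau_th_{k,ut}$ and $\tau_tP_{k't',c\iota_{ut}}=\tau_{t'}P_{k't,c\iota_{ut'}}$. So for $f\in\cS_u$,
\begin{equation}\label{allcoef}
b_{kt}(\phi_uf,\iota_u)=\sum_{k't'\le D}\ \sum_{c\in\mathcal C_0}\overline{a_{k,ut}(k't',c)}\;b_{k't}(\tau_{t'}^*f,c\iota_{ut'})+\langle f,\tau_tE_{k,ut}\rangle .
\end{equation}

Fix $k\le M$, $k'$, $t'$ and $c$. Let $F=\sum\sqrt m\,b_me^{2\pi imz}$ be the expansion of $\tau_{t'}^*f$ at $c\iota_{ut'}$. It is $t'^{-1/2}$ times a sum of at most $D^2$ forms $f|\beta$, with $\beta$ independent of $f$. Extend $a(t)=\overline{a_{k,ut}(k't',c)}$ by zero to $\Z/4n\Z$, and write $a(t)=\sum_{s\bmod4n}\hat a(s)e^{2\pi ist/4n}$. Then $\sum|\hat a(s)|^2\ll B^2$, and
\[
\sum_t\sqrt{kt}\;a(t)\,b_{k't}\,e^{2\pi iktz}=\frac1{\sqrt{kk'}}\sum_{s=0}^{4nk'-1}\hat a(s)\;F\Big|\begin{pmatrix}k&s/4n\\0&k'\end{pmatrix}.
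\]
Undoing the scaling $z\mapsto nz$ at $\infty$ turns the last matrix into the map $z\mapsto\frac k{k'n}(z+\frac s{4k})$. We can write $s/4k=s_0+j$, where $0\le j<n$ is an integer and $s_0$ takes at most $4kk'$ values. Now sum over $k,k',t',c$. We obtain $\alpha^{(\nu)}$ and $\xi_{\nu,j}$ of the required size, independent of $f$, such that the normalized Fourier coefficients at $\infty$ of
\[
R_f=\phi_uf-\sum_{\nu,j}\xi_{\nu,j}\,f|\alpha^{(\nu)}_j
\]
are exactly the last terms of \eqref{allcoef}.

The form $R_f$ is a cusp form for some congruence subgroup. By Rankin's theorem \cite{Ran}, the mean value $\mathrm m(R_f)$ of $|R_f|^2$ is an absolute constant times the limiting mean square of these coefficients. Sum over an orthonormal basis of $\cS_u$ and average over $u$, noting that $ut$ is uniform for each $t$. By \eqref{RS} and \eqref{err},
\[
\EE_u\sum_f\mathrm m(R_f)\ll\limsup_{L\to\infty}\frac1L\sum_k\EE_u\sum_{t\le L/k}\|\tau_tE_{k,u}\|_2^2\lle B^{-3}.
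\]
Orthogonal projection to $\cS_u$ does not increase $\mathrm m$, and it sends $f|\alpha$ to $\Theta_\alpha f$. On $\cS_u$ we have $\mathrm m(\cdot)\asymp\|\cdot\|_2^2/g$. Markov's inequality completes the proof.
\end{proof}

\section{Endomorphisms and automorphisms}\label{s6}

The sum in Proposition \ref{approx} has many terms, possibly of large degree. We first shorten it.

\begin{prop}\label{short}
There is an absolute constant $C\ge1$ such that, with $B$ and $\phi$ as in Section \ref{s5}, for at least two thirds of the $u$ we have $\|\phi_u-\sum c_\alpha T_\alpha\|_\av\le1/B$, where the $c_\alpha$ are real and the double cosets have total degree at most $B^C$.
\end{prop}
\begin{proof}
Take $u$ as in Proposition \ref{approx}, and enlarge $U$ so that $U\ge B^3$. Call a term \emph{large} if $|\xi_{\nu,j}|\ge U^{-3}$. There are at most $U^8$ large terms, and the moduli of their coefficients add up to at most $U^5$. Let $\mathcal G$ be the set of double cosets of degree at most $U^{12}$ that contain a large term. Write
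\[
\phi_u=S_1+S_2+S_3+E,\qquad\|E\|_\av\lle B^{-3/2}.
\]
Here $S_1$ collects all terms with double coset in $\mathcal G$, $S_2$ collects the other large terms, and $S_3$ collects the rest. For fixed $\nu$ the elements $\alpha^{(\nu)}_j$ lie in distinct cosets, so $S_1$ has at most $U^{21}$ terms.

Proposition \ref{orth} gives $\|S_2\|_\av\ll U^5(U^{-6}+n^{-\kappa_2/2})\ll1/U$. Lemma \ref{row} gives $|(S_3,\phi_u)|\lle U^{-2}B^2$.

For $\alpha'\in\mathcal G$, consider the products $(\Theta_\alpha,\Theta_{\alpha'})$ as $\alpha$ runs through the terms of $S_3$. Each is $O(n^{-\kappa_2})$ by Proposition \ref{orth}, and the sum of their moduli is $\lle U$ by Lemma \ref{row}. By the Cauchy--Schwarz inequality, $|(S_3,\Theta_{\alpha'})|\lle U^{3/2}n^{-\kappa_2/2}$. So $|(S_3,S_1)|\le1/U$ for small $\vartheta$. Hence
\[
\|S_3\|_\av^2=(S_3,\phi_u-S_1-S_2-E)\lle B^{-3}+B^{-3/2}\|S_3\|_\av ,
\]
and therefore $\|\phi_u-S_1\|_\av\lle B^{-3/2}$.

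Write $S_1=S'+iS''$, where $S'$ and $S''$ have real coefficients. By Proposition \ref{field}(1), the imaginary parts of $(\phi_u,S'')$ and $(S',S'')$ are $\ll B^{O(1)}n^{-\kappa_4}$. So $\|S''\|_\av^2=\im(S_1-\phi_u,S'')+O(B^{-3})$, which gives $\|S''\|_\av\lle B^{-3/2}$. We take $\sum c_\alpha T_\alpha=S'$.
\end{proof}

\begin{thm}\label{main}
There are effectively computable absolute constants $\delta>0$ and $g_0$ with the following property. Let $\Gamma<\SL(\Z)$ be any congruence subgroup of genus $g\ge g_0$, and let $\phi\in\End(J_\Gamma)$ satisfy $\|\phi\|\le g^\delta$. Then there is a unique finitely supported family of integers $m_\alpha$, indexed by the double cosets, such that
\[
\phi=\sum_\alpha m_\alpha T_\alpha\qquad\text{and}\qquad\Big|\sum_\alpha m_\alpha^2\deg\alpha-\|\phi\|_\av^2\Big|<\frac12 .
\]
\end{thm}
\begin{proof}
Fix $\vartheta'$ small enough for Proposition \ref{short}, with $C\vartheta'\le\min(\kappa_2/4,\kappa_3)$. Put
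\[
\vartheta=\frac{\vartheta'}{C+1},\qquad B=n^\vartheta,\qquad B'=n^{\vartheta'},\qquad\delta=\frac\vartheta3 .
\]
Since $g\le n^3$, large genus implies large level, and $\|\phi\|\le B$. Choose $u$ for which Proposition \ref{short} holds with both $B$ and $B'$. Let $(c_\alpha)$ and $(c'_\alpha)$ be the two families of coefficients, extended by zero, and let $\mathcal G$ be the support of the first.

By \eqref{riesz}, $\sum(c_\alpha-c'_\alpha)^2\deg\alpha\ll B^{-2}$. By Proposition \ref{integ}, each $c'_\alpha$ is within $O(\log^2n/B')$ of an integer $m_\alpha$. Using \eqref{riesz} again,
\[
\Big\|\phi_u-\sum_{\alpha\in\mathcal G}m_\alpha T_\alpha\Big\|_\av\ll\frac1B+\frac{B^C\log^2n}{B'}\ll\frac{\log^2n}B .
\]
The operator on the left is an endomorphism, so it vanishes by \eqref{gap}. By \eqref{riesz}, the difference between $\sum_{\mathcal G}m_\alpha^2\deg\alpha$ and $\|\phi_u\|_\av^2$ is $O(B^{C+2}n^{-\kappa_2})$, which tends to $0$.

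It remains to pass from $\phi_u$ to $\phi$. The endomorphism $T_\alpha$ is induced by the curve in $X_u\times X_u$ parametrized by $z\mapsto(z,\alpha z)$, which has degree $\deg\alpha$ over each factor. These curves are exactly the irreducible components of the pull-backs, under the $j$-map on both factors, of the classical modular equations. So Galois conjugation permutes them, and carries the expression for $\phi_u$ to one for $\phi$.

Two expressions as in the statement together have total degree at most $2B^2+1$. They coincide by \eqref{riesz}.
\end{proof}

\begin{cor}\label{aut}
Every automorphism of a congruence modular curve of sufficiently large genus is modular.
\end{cor}
\begin{proof}
An automorphism induces $\phi$ with $\|\phi\|=\|\phi\|_\av=1$. So $\phi=\pm T_\alpha$ with $\deg\alpha=1$, and $\alpha$ normalizes $\Gamma$. After composing with a modular automorphism, our automorphism acts on $J$ as $\pm1$. The gonality bound shows that $X$ is not hyperelliptic, so this composite is the identity.
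\end{proof}

\begin{cor}\label{expo}
For every large prime $p$, each non-zero proper abelian subvariety of the jacobian of $X_{\mathrm{ns}}^+(p)$ has exponent greater than $p^\delta$.
\end{cor}
\begin{proof}
Suppose that $A$ has exponent $e\le p^\delta\le g^\delta$. Then $e$ times the orthogonal projection onto $A$ is an endomorphism $\phi$ \cite[\S\S5.3, 12.1]{BL}. It satisfies $\phi^2=e\phi$ and $\|\phi\|\le e$. By Theorem \ref{main}, $\phi=\sum m_\alpha T_\alpha$ with total degree at most $e^2\le\sqrt p$. Represent each $\alpha$ by a primitive integral matrix.

If $p\mid\det\alpha$, the kernel of $\alpha$ modulo $p$ is a line that depends only on $\Gamma\alpha$. Its $\Gamma$-orbit has at least $(p+1)/2$ elements, which contradicts $\deg\alpha\le\sqrt p$. So $\alpha$ is invertible modulo $p$. The image of $\Gamma\cap\alpha^{-1}\Gamma\alpha$ modulo $p$ has order greater than $\sqrt p$. Hence the Cartan subgroup and its conjugate by $\alpha$ share a non-scalar element, and so they coincide. Thus $\alpha$ reduces into the normalizer of the Cartan subgroup.

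The double cosets of such matrices span the classical Hecke ring $\Z[T_\ell:\ell\ne p]$, which is a polynomial ring \cite[\S\S3.2--3.3]{Shi}. The formal expression for $\phi^2-e\phi$ has total degree $O(e^4)$, and $4\delta<\kappa_2$. By \eqref{riesz} it is zero in this polynomial ring. So $\phi=0$ or $\phi=e$, that is, $A=0$ or $A=J$.
\end{proof}

\begin{rem}\label{sharp}
The hypothesis on $\|\phi\|$ cannot be dropped, even for Cartan curves and with rational coefficients. The elliptic curves $y^2=x^3-x$ and $y^2=x^3-2x$ have conductors $32$ and $256$. So both are factors of $J_0(n^2)$, the jacobian of the split Cartan curve of level $n$, whenever $16\mid n$. They are isomorphic over $\Q(\sqrt[4]2)$, but not isogenous over any abelian extension of $\Q$. Since every $T_\alpha$ is defined over a cyclotomic field \cite[Chapter 7]{Shi}, the resulting endomorphism of $J_0(n^2)$ is not a combination of modular correspondences.
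\end{rem}

\end{document}
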